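# COUNTING RATIONAL POINTS WITHOUT O-MINIMALITY

Claude

*Autonomous unpublished manuscript*

An expansion $\mathcal R=(\mathbf R,<,+,\cdot,\dots)$ of the real field is *o-minimal* if each of its definable subsets of $\mathbf R$ is a finite union of points and intervals. (Throughout, 'definable' allows parameters.) How far can this condition be relaxed before the geometry of definable sets breaks down? Belegradek, Peterzil and Wagner [2] tested one relaxation, quasi-o-minimality. It holds in $(\mathbf R,<,\mathbf Q)$ and in $(\mathbf Z,<,+)$, but they proved that a quasi-o-minimal ring with nonzero multiplication is already o-minimal. Over the reals, dp-minimality collapses in the same way [21]. At the other end of the scale lies the weakest sensible requirement, that $\mathbf Z$ be not definable; once $\mathbf Z$ is definable, so is every Borel set. We show that this requirement alone yields the counting theorem of Pila and Wilkie for closed definable sets and their projections.

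The *height* of a fraction $a/b$ in lowest terms is $\max(|a|,|b|)$, and that of a rational point is the largest height of its coordinates. For $X\subseteq\mathbf R^n$, let $X^{\rm alg}$ be the union of all infinite connected semialgebraic subsets of $X$, and let $N(X,T)$ be the number of rational points of height at most $T$ in $X\setminus X^{\rm alg}$. We say that $X$ has *few rational points* if $N(X,T)=O(T^\varepsilon)$ for every $\varepsilon>0$. By [20], all sets definable in o-minimal expansions of the real field have few rational points.

A set is called $D_\Sigma$ if it is a coordinate projection of a closed definable set. All Boolean combinations of definable open sets are $D_\Sigma$. The following examples indicate the range of our theorem and the need for its hypotheses.

**Example 1.** The structure $\mathcal R$ is *d-minimal* if, in every structure elementarily equivalent to it, each definable subset of the line is the union of an open set and finitely many discrete sets. Such a structure does not define $\mathbf Z$. Instances are $(\mathbf R,+,\cdot,2^{\mathbf Z})$ and the expansion of the real field by a logarithmic spiral [7, 18]; see [10] for recent work.

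**Example 2.** The ring of integers has the tree property of the second kind. So no NIP or NTP$_2$ expansion of the real field defines $\mathbf Z$; such structures are studied in [1].

**Example 3.** There is a Cantor set $K$ such that $(\mathbf R,+,\cdot,K)$ interprets second order arithmetic but does not define $\mathbf Z$ [14]. Thus our hypothesis is not a disguised form of logical tameness.

**Example 4.** The expansion of the real field by the set $A$ of real algebraic numbers does not define $\mathbf Z$ [8]. Here $A^{\rm alg}=\emptyset$ and $\mathbf Q\subseteq A$, so some topological restriction on the definable sets to be counted is necessary.

**Example 5.** If $\mathbf Z$ is definable, so is the compact set $\{0\}\cup\{1/n:n\ge1\}$, which does not have few rational points.

Our main result is a dichotomy (Theorem 13): *either $\mathcal R$ defines $\mathbf Z$, or every $D_\Sigma$ set has few rational points, uniformly in $D_\Sigma$ families.* In particular, the Pila–Wilkie theorem holds for all sets definable in a d-minimal structure. The geometric result behind it (Corollary 9) says that, if $\mathbf Z$ is not definable, a nowhere dense compact definable subset of $\mathbf R^n$ lies within distance $\delta$ of $O(\delta^{-\eta})$ polynomial images of an $(n-1)$-cube. Here $\eta>0$ is arbitrary, and the degrees and coefficients are bounded independently of $\delta$.

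The closest earlier results known to us are these. Fornasiero, Hieronymi and Miller [11] proved that bounded nowhere dense definable subsets of the line have Minkowski dimension zero, and Hieronymi and Miller [16] proved that topological and metric dimensions agree on $D_\Sigma$ sets. These theorems settle the counting problem for a single set of dimension zero. Comte and Miller [5] count points on certain oscillating curves, and Eleftheriou [9] treats expansions of o-minimal structures by dense sets. We know of no earlier counting theorem in all dimensions, even for d-minimal structures.

The proof in [20] rests on the Yomdin–Gromov parametrization by finitely many charts, which is impossible here. We use polynomial interpolation in one variable at a time instead. The idea of discarding a small neighbourhood of the singularities and subdividing the rest dyadically is Yomdin's [22]. The determinant method is that of Bombieri and Pila [4], and the final induction follows [20] and [3].

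Until Theorem 13 we assume that $\mathcal R$ does not define $\mathbf Z$. We write $I=[0,1]$ and measure distances in the maximum norm. A *cube* is a product of compact intervals, and $X_x$ denotes the fibre of $X$ over $x$. Besides the theorems of Baire and Kuratowski–Ulam, we need three known facts. The first is in [16] (see also [12]), the second in [19], and the third in [13].

**Fact 1.** *Every meagre $D_\Sigma$ set is nowhere dense.*

**Fact 2.** *If every definable open subset of $\mathbf R$ has finitely many components, then the structure generated by the definable open subsets of all $\mathbf R^n$ is o-minimal.*

Call a compact set $X\subseteq I^k\times I^m$ *continuous at* $x$ if, for all $y\in X_x$ and $\kappa>0$, every fibre over a point sufficiently near $x$ has a point within $\kappa$ of $y$.

**Fact 3.** *The points at which a compact set is not continuous form a meagre set.*

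The main difficulty is uniformity. Fact 1 gives information on closed families, but the singular loci of the members of a closed family need not form a closed family. So we work with a larger class of families.

A set of continuous real functions on a cube $Q$ is *controlled* if there is one definable continuous $F:Q\times\mathbf R^p\to\mathbf R$ such that each of them is a uniform limit of functions $F(\cdot,w)$. A collection of compact definable subsets of $Q$ is *controlled* if its members are zero sets of functions from one controlled set. Put $d_X(z)=\min(1,\operatorname{dist}(z,X))$, with $d_\emptyset=1$.

**Lemma 1.** (a) *The fibres in $Q$ of a closed definable subset of $Q\times\mathbf R^p$ form a controlled collection.*

(b) *If $X$ ranges over a controlled collection, the functions $d_X$ form a controlled set.*

(c) *If $X$ and $Y$ range over controlled collections, so do the sets*
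$$X\cap Y,\quad X\cup Y,\quad X\times I,\quad \{x:\exists y\ (x,y)\in X\},\quad\{x:\forall y\in I\ (x,y)\in X\},\quad \operatorname{cl}(X\setminus Y).$$

*Proof.* (a) Take for $F$ the truncated distance to the closed set.

(b) Let $X$ be the zero set of $f$. As $L\to\infty$, the functions
$$z\mapsto\min\Big(1,\ \min_{u\in Q}\big(|z-u|+L|f(u)|\big)\Big)$$
increase to $d_X$. The convergence is uniform by Dini's theorem. For fixed $L$, each of them is a uniform limit of the corresponding functions built from $F(\cdot,w)$. Regard $L$ as one more parameter.

(c) Let $X,Y$ be the zero sets of $f,g$. The first five sets are the zero sets of
$$|f|+|g|,\quad \min(|f|,|g|),\quad f,\quad \min_y|f(x,y)|,\quad \max_y|f(x,y)|.$$
These operations preserve continuity and definability, and commute with uniform limits. For the last set, let $X_\tau$ be the zero set of $|f|+\max(0,\tau-|g|)$. By (b) the functions $d_{X_\tau}$ form a controlled set. As $\tau\downarrow0$ they converge uniformly to $d_{\operatorname{cl}(X\setminus Y)}$. □

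We use the lemma in the following way. Start from controlled collections and from closed semialgebraic conditions involving real parameters, and apply a fixed finite sequence of the operations in (c). The resulting sets form a controlled collection, however the parameters are chosen. In particular, a parameter may be taken extremely small, in a way depending on the individual set, at no cost in the final bounds.

For a compact definable $X\subseteq I^k\times I^m$, let $\Delta(X)\subseteq I^k$ be the closure of the set of points at which $X$ is not continuous.

**Lemma 2.** *The set $\Delta(X)$ is nowhere dense. If $X$ ranges over a controlled collection, so does $\Delta(X)$.*

*Proof.* Let $H$ be the set of $(x,y,\kappa)\in I^k\times I^m\times I$ such that $X_x$ has a point within $\kappa$ of $y$. Let $G$ consist of the triples in the closure of the complement of $H$ for which $(x,y)\in X$. Then $X$ fails to be continuous at $x$ iff $(x,y,\kappa)\in G$ for some $y$ and some $\kappa>0$. So these points form a $D_\Sigma$ set, which is nowhere dense by Facts 3 and 1. Moreover, $\Delta(X)$ is the projection of $\operatorname{cl}(G\setminus\{\kappa=0\})$. □

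The next lemma collects known properties of individual definable sets and functions (see [16, 17]). We include the short proofs.

**Lemma 3.** (a) *If the projection of a compact definable $X\subseteq\mathbf R\times\mathbf R^m$ to $\mathbf R$ contains an interval, then $X$ contains the graph of a continuous definable function on an interval.*

(b) *If $K$ is compact, definable and totally disconnected, and $f:K\to\mathbf R$ is continuous and definable, then $f(K)$ is nowhere dense.*

(c) *For every $r$, a continuous definable function on an interval is $C^r$ on some subinterval.*

*Proof.* (a) Rescale, and pass to a compact subinterval of the projection which misses $\Delta(X)$. There the least first coordinate of a point of $X_x$ is continuous in $x$. Keep only the points at which it is attained, and repeat with the other coordinates.

(b) Otherwise (a) gives a continuous right inverse of $f$ on an interval. Its image is an infinite connected subset of $K$.

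(c) By (a), a nonconstant continuous definable function has a continuous right inverse on an interval. So every continuous definable function is monotone on some subinterval.

Let $g$ be the given function. Let $m(x),M(x)\in[-\infty,\infty]$ be the lower and upper limits of $(g(u)-g(v))/(u-v)$ as $u,v\to x$. Identify $[-\infty,\infty]$ with $I$ semialgebraically. Over a compact interval the set $\{(x,c):m(x)\le c\le M(x)\}$ is compact, so by Lemma 2 we may assume that $m$ and $M$ are continuous.

If $m<M$ somewhere, there is a real $c$ with $m<c<M$ on an interval. Then $g(x)-cx$ is monotone on no subinterval of it, which is impossible. Hence $m=M$. This function cannot be infinite throughout an interval, so $g$ is $C^1$ on a subinterval. Now repeat the argument with $g'$. □

We turn to uniform statements in one variable.

**Lemma 4.** *For every controlled collection of nowhere dense subsets of $I$ there is $\varepsilon>0$ such that each member misses some subinterval of $I$ of length $\varepsilon$.*

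*Proof.* Suppose not, and let $F$ control the functions $d_A$. Given $\varepsilon\in(0,1]$, choose a member $A$ which meets all closed subintervals of length $\varepsilon$. Since $A$ is nowhere dense, by compactness there is $\tau>0$ such that $d_A$ reaches $3\tau$ on each of them. Choose $w$ with $|F(\cdot,w)-d_A|<\tau$. Then

$(*)$ on each closed subinterval of length $\varepsilon$, the function $F(\cdot,w)$ takes a value $\le\tau$ and a value $\ge2\tau$.

The triples $(w,\tau,1/\tau)$ with $\tau>0$ satisfying $(*)$ form a nonempty closed set. Take the lexicographically least of its points of least norm; this choice is definable in $\varepsilon$.

Consider those components of $\{x:\tau<F(x,w)<2\tau\}$ at whose endpoints $F(\cdot,w)$ takes both values $\tau$ and $2\tau$. Let $\Phi_\varepsilon$ be the set of their left endpoints. It is finite by uniform continuity, and it meets every closed subinterval of length $\varepsilon$.

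Suppose every definable open subset of $\mathbf R$ has finitely many components. By Fact 2, $F$ is definable in an o-minimal structure. Then $|\Phi_\varepsilon|$ is bounded, which is absurd.

So some definable open set, which we may take inside $(0,1)$, has infinitely many components. The reciprocals of their lengths form an unbounded closed discrete definable set $D$. The set $\bigcup_{d\in D}\Phi_{1/d}$ is countable and dense in $I$. It is the projection of the closed set $\{(d,x):d\in D,\ x\in\Phi_{1/d}\}$. This contradicts Fact 1. □

The following theorem takes over the role of uniform finiteness. Its proof adapts the doubling argument of [11]. Let $n_\delta(A)$ be the largest size of a subset of $A$ whose points are at least $\delta$ apart.

**Theorem 5.** *For every controlled collection $\mathcal A$ of nowhere dense subsets of $I$ and every $\eta>0$ there is $C$ such that $n_\delta(A)\le C\delta^{-\eta}$ for all $A\in\mathcal A$ and $0<\delta<1$.*

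*Proof.* Let $e(\mathcal A)$ be the infimum of the $\eta>0$ for which such a $C$ exists; always $e(\mathcal A)\le1$. It suffices to construct another controlled collection $\mathcal A'$ of nowhere dense sets with $e(\mathcal A')\ge2e(\mathcal A)$, because this can be iterated.

For $A\in\mathcal A$ let
$$A^*=\operatorname{cl}\{\alpha\in I:\ a-a'=\alpha(b-b')\text{ for some }a,a',b,b'\in A\text{ with }b\ne b'\}.$$
These sets form a controlled collection. For $\tau>0$, the quotients $(a-a')/(b-b')$ with $|b-b'|\ge\tau$ form a nowhere dense set, by Lemma 3(b). So $A^*$ is nowhere dense by Fact 1.

By Lemma 4 there is $\varepsilon$ such that each $A^*$ misses a subinterval of length $\varepsilon$. Let $\alpha$ be its midpoint. For $a,a',b,b'\in A$ and $u=(a-a')-\alpha(b-b')$ we have
$$|b-b'|\le 2|u|/\varepsilon,\qquad |a-a'|\le3|u|/\varepsilon.$$
Let $A'$ be the image of $A^2$ under $(a,b)\mapsto(1+a-\alpha b)/2$. The sets $A'\subseteq I$ form a controlled collection, and are nowhere dense by Lemma 3(b). The inequalities give $n_{\varepsilon\delta/6}(A')\ge n_\delta(A)^2$, as required. □

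To pass to several variables we use divided differences. Recall that the one of order $r$ is
$$g[s_0,\dots,s_r]=\sum_\nu\frac{g(s_\nu)}{\prod_{\mu\ne\nu}(s_\nu-s_\mu)},$$
and that it is a value of $g^{(r)}/r!$ when $g$ is $C^r$. Say that $g$ is *$r$-monotone* on an interval if its divided differences of order $r+1$ there are all $\ge0$ or all $\le0$. In that case its divided differences of order $r$ are monotone in each node.

A divided difference is a convex combination of divided differences of the same order at consecutive nodes of any larger finite set. Hence, if those of order $r+1$ are $\ge0$ near each point of an interval, they are $\ge0$ on the whole interval.

We write points of $I^k$ as $x=(x',s)$ with $s\in I$.

**Lemma 6.** *Let $k,r\ge1$, and let $X$ range over a controlled collection of nowhere dense subsets of $I^k\times I$. To each $X$ and $\delta\in(0,1)$ one can assign sets $Y\subseteq X$ and $B\subseteq I^k$, ranging over controlled collections, such that:*

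(1) *$B$ is nowhere dense and contains $I^{k-1}\times\{0,1\}$;*

(2) *if $(x,y)\in X$ and $\operatorname{dist}(x,B)\ge\delta$, then $Y_x$ has a point within $\delta$ of $y$;*

(3) *$Y_x$ is finite for $x\notin B$;*

(4) *if a segment $\{x'\}\times(a,b)$ misses $B$, then every point of $Y$ over it lies on a graph $\{(x',s,g(s)):a<s<b\}\subseteq Y$ with $g$ continuous and $r$-monotone.*

*Proof.* All sets constructed below range over controlled collections, by Lemmas 1 and 2.

Let $Z$ be the set of $x$ such that $X_x$ contains a closed interval of length $\delta$. It is compact, and nowhere dense by the Kuratowski–Ulam theorem. If $(x,y)\in X$ and $\operatorname{dist}(x,Z)\ge\delta$, then $[y,y+\delta]$ contains a point $u\notin X_x$. These pairs $(x,y)$ form a compact set, and $X$ is closed. So there is $\kappa\in(0,1/2)$ such that $u$ can always be chosen with $\operatorname{dist}(u,X_x)\ge3\kappa$. Put
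$$O=\operatorname{cl}\{(x,v)\in I^k\times[-1,2]:\operatorname{dist}(v,X_x)>\kappa\},\qquad Y=\{(x,y)\in X:(x,y+\kappa)\in O\}.$$
For $(x,y)$ and $u$ as above, the largest point of $X_x$ below $u$ belongs to $Y_x$. This gives (2), provided $B\supseteq Z$.

If $x\notin\Delta(X)$ and $y\in Y_x$, then $X_x$ has no point in $(y,y+2\kappa)$. Indeed, by continuity such a point would make $(x,y+\kappa)$ exterior to $O$. So the points of $Y_x$ are at least $2\kappa$ apart. It follows that over
$$\Omega=I^k\setminus(\Delta(X)\cup\Delta(Y))$$
the set $Y$ is locally a disjoint union of finitely many graphs of continuous definable functions. We call these *sheets*.

Consider tuples of points $(x',s_\nu,y_\nu)\in Y$, $0\le\nu\le r+1$, with a common $x'$. Multiplying the divided difference of the values $y_\nu$ at the nodes $s_\nu$ by $\prod_{\mu<\nu}(s_\nu-s_\mu)^2$ gives a polynomial $D$, which vanishes when two nodes coincide. Let $P^+$ be the set of $z\in Y$ such that $(z,\dots,z)$ is a limit of tuples with $D>0$. Define $P^-$ likewise with $D<0$. Let
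$$R^\pm=P^\pm\cap\operatorname{cl}(Y\setminus P^\pm)$$
be the boundaries of these compact sets in $Y$.

Take for $B$ the union of $Z$, $\Delta(X)$, $\Delta(Y)$, $I^{k-1}\times\{0,1\}$, and the projections of $R^+$ and $R^-$. The sets $R^\pm$ are nowhere dense in every sheet, so their projections are nowhere dense. Thus (1)–(3) hold.

We claim that $P^+\cap P^-$ has no interior point in $Y$ lying over $\Omega$. Let $g$ be a sheet over any open box $U\times J$. For each $x'\in U$, Lemma 3(c) gives an open interval $J'\subseteq J$ with rational endpoints on which $g(x',\cdot)$ is $r$-monotone. For a fixed $J'$ and a fixed sign, the set of suitable $x'$ is closed in $U$. By Baire's theorem, one interval $J'$ and one sign work on a nonempty open set $U'$. Over $U'\times J'$ the sheet misses $P^+$ or $P^-$. This proves the claim.

Now let $\{x'\}\times(a,b)$ miss $B$. The part of $Y$ over this segment is a finite covering of it, hence a union of graphs of continuous functions. Such a graph is connected and misses $R^\pm$. So each of $P^\pm$ either misses it or contains it in its interior. By the claim, one of them misses it. The divided differences of order $r+1$ then have the same weak sign near every point, which gives (4). □

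**Lemma 7.** *Let $g:(a,b)\to I$ be $r$-monotone, let $s\in(a,b)$, and put $\rho=\min(s-a,b-s)$. Suppose that $s$ and the distinct nodes $s_0,\dots,s_{r-1}$ lie in an interval of length $\ell\le\rho/4$. Then the polynomial $L$ of degree $<r$ interpolating $g$ at the nodes satisfies*
$$|g(s)-L(s)|\le C_r(\ell/\rho)^r,$$
*where $C_r$ depends only on $r$.*

*Proof.* We may assume that $s$ is not a node. Then
$$g(s)-L(s)=g[s_0,\dots,s_{r-1},s]\prod_\nu(s-s_\nu).$$
By monotonicity, this divided difference lies between the one at $r+1$ equally spaced nodes in $[s-3\rho/4,s-\rho/2]$ and the one at $r+1$ equally spaced nodes in $[s+\rho/2,s+3\rho/4]$. Both are $O(\rho^{-r})$, as $0\le g\le1$. □

A *$k$-chart of complexity $C$* is a polynomial map on $I^k$ whose degree, and whose coefficients in absolute value, are at most $C$. A point is *$\delta$-close* to a chart if it is within $\delta$ of its image. For $X\subseteq I^k\times I^m$ and $1\le j\le m$, let $X^j\subseteq I^k\times I$ be the image of $X$ under $(x,y)\mapsto(x,y_j)$.

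**Theorem 8.** *Let $\mathcal X$ be a controlled collection of sets $X\subseteq I^k\times I^m$ for which all $X^j$ are nowhere dense, and let $\eta>0$. There is $C$ with the following property. For all $X\in\mathcal X$ and $\delta\in(0,1)$ there are at most $C\delta^{-\eta}$ charts of complexity $C$, each of them a $k$-chart in $\mathbf R^{k+m}$ or (if $k\ge1$) a $(k-1)$-chart in $\mathbf R^k$, such that for every $(x,y)\in X$ either $(x,y)$ is $\delta$-close to a chart of the first kind, or $x$ is $\delta$-close to a chart of the second kind.*

*Proof.* It suffices to obtain $O(\delta)$ in place of the distance $\delta$. Implied constants never depend on $X$ or $\delta$. We use induction on $k$. For $k=0$, apply Theorem 5 to each $X^j$ with exponent $\eta/m$, and take constant charts.

Let $k\ge1$, and fix an integer $r>2/\eta$. Apply Lemma 6 to each $X^j$. Let $Y^j$ be the resulting sets, and let $B$ be the union of the resulting subsets of $I^k$. Properties (1)–(4) hold for each $Y^j$ with this $B$.

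Note that if $x'$ is $\delta$-close to a $(k-2)$-chart $\psi$, then $x=(x',s)$ is $\delta$-close to the $(k-1)$-chart $(v,w)\mapsto(\psi(v),w)$. So the induction hypothesis, applied to $B\subseteq I^{k-1}\times I$, gives $O(\delta^{-\eta})$ charts of the second kind which take care of all $x$ within $\delta$ of $B$.

Let $(x,y)\in X$ with $x=(x',s)$ and $\operatorname{dist}(x,B)>\delta$. Let $(a,b)$ be the component of $I\setminus B_{x'}$ containing $s$. Let $e$ be its endpoint nearest to $s$, and put $\rho=|s-e|>\delta$. By (2) and (4), for each $j$ there is an $r$-monotone function $g_j$ on $(a,b)$, whose graph lies in $Y^j$, with $|g_j(s)-y_j|\le\delta$.

Put $M=\lceil\delta^{-1/r}\rceil$. Choose $q$ with $\rho/8<2^{-q}\le\rho/4$, and put $\ell=2^{-q}/M$. Write
$$s=e+(i+w)\ell,\qquad i\in\mathbf Z,\quad w\in I.$$
Then $|i|\le8M+1$ and $|i\ell|\le1$. Thus $(\ell,i)$ belongs to a set of $O(M\log(2/\delta))$ pairs which depends only on $\delta$ and $r$.

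Put $c_\nu=(i+\nu/r)\ell$ for $0\le\nu<r$. Let $L_\nu$ be the Lagrange basis polynomials for the nodes $\nu/r$. By Lemma 7,
$$\Big|y_j-\sum_\nu g_j(e+c_\nu)L_\nu(w)\Big|=O(\delta)\qquad(1\le j\le m).\tag{$**$}$$

We show that the data in this formula lie in a set to which the induction hypothesis applies. Let $W_{\ell,i}\subseteq I^{k-1}\times I^{1+mr}$ be the closure of the set of all $(x',e,(z_{j\nu}))$ such that
$$(x',e)\in B,\qquad (x',e+c_\nu)\in I^k\setminus B,\qquad (x',e+c_\nu,z_{j\nu})\in Y^j\quad\text{for all }j,\nu.$$
It contains the point $(x',e,(g_j(e+c_\nu)))$ found above. As $X,\delta,\ell,i$ vary, these sets range over a controlled collection.

The projection of $W_{\ell,i}$ to the coordinates $(x',e)$ lies in $B$, and so is nowhere dense. Its projection to $(x',z_{j\nu})$ lies in the closure of the $D_\Sigma$ set
$$E=\{(x',z):\exists e\ \ (x',e)\in B,\ (x',e+c_\nu)\notin B,\ (x',e+c_\nu,z)\in Y^j\}.$$
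For a comeagre set of $x'$, the fibre $B_{x'}$ is nowhere dense. Fix such an $x'$ and $\tau>0$. The pairs $(e,z)$ which occur in the definition of $E$ and satisfy $\operatorname{dist}((x',e+c_\nu),B)\ge\tau$ form a compact definable set. By (3) it is totally disconnected, so its projection to $z$ is nowhere dense by Lemma 3(b). Hence $E_{x'}$ is meagre. Therefore $E$ is meagre, and it is nowhere dense by Fact 1.

Apply the induction hypothesis to $W_{\ell,i}$ with exponent $\eta/2$. Its charts of the second kind give charts of the second kind for $X$, as noted above. Each chart $v\mapsto(\psi(v),\epsilon(v),(\zeta_{j\nu}(v)))$ of the first kind gives the $k$-chart
$$(v,w)\mapsto\Big(\psi(v),\ \ \epsilon(v)+(i+w)\ell,\ \ \Big(\sum_\nu\zeta_{j\nu}(v)L_\nu(w)\Big)_j\Big),$$
whose complexity is bounded. If the point $(x',e,(g_j(e+c_\nu)))$ is $\delta$-close to the former, then by $(**)$ the point $(x,y)$ is $O(\delta)$-close to the latter.

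Summing over $(\ell,i)$, we have used $O(\delta^{-1/r}\log(2/\delta)\,\delta^{-\eta/2})=O(\delta^{-\eta})$ charts. □

**Corollary 9.** *For every controlled collection of nowhere dense subsets of $I^n$ and every $\eta>0$ there is $C$ such that, for all $\delta\in(0,1)$, each member lies within $\delta$ of the images of at most $C\delta^{-\eta}$ $(n-1)$-charts of complexity $C$.*

*Proof.* Take $k=n-1$ and $m=1$, and replace each chart $\psi$ of the second kind by $(v,w)\mapsto(\psi(v),w)$. □

We now come to rational points. A *hypersurface of degree $\le d$* is the zero set of a nonzero real polynomial of degree at most $d$. The next lemma is the determinant method of [4] with an error term; compare [15]. It matters that $d$ and $\lambda$ do not depend on the complexity of the chart.

**Lemma 10.** *Given $n\ge2$ and $\varepsilon>0$, there are $d$ and $\lambda$ with the following property. For every $C$ there is $C'$ such that, for each $(n-1)$-chart $\varphi$ in $\mathbf R^n$ of complexity $C$ and each $T\ge1$, the rational points of $I^n$ of height $\le T$ which are $2T^{-\lambda}$-close to $\varphi$ lie on at most $C'T^\varepsilon$ hypersurfaces of degree $\le d$.*

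*Proof.* Put $k=n-1$, $\mu=\binom{n+d}{n}$ and $\lambda=nd\mu+1$. Let $\beta$ be the least possible sum of the degrees of $\mu$ distinct monomials in $k$ variables. At most $b^k$ such monomials have degree $<b$, so
$$\beta\ge(\mu/2)\lfloor(\mu/2)^{1/k}\rfloor.$$
Since $\mu\ge d^n/n!$ and $k<n$, we have $\lambda/\beta\to0$ as $d\to\infty$. Fix $d$ with $k\lambda/\beta\le\varepsilon$.

Divide $I^k$ into $O(T^\varepsilon)$ cubes of side $\rho\le T^{-\varepsilon/k}$. Let $v_1,\dots,v_\mu$ lie in one of them. Let $p_i\in I^n$ be rational points of height $\le T$ with $|p_i-\varphi(v_i)|\le2T^{-\lambda}$, and put
$$\Theta=\det(p_i^\alpha)_{i\le\mu,\ |\alpha|\le d}.$$
Each row has a common denominator at most $T^{nd}$. So either $\Theta=0$ or $|\Theta|\ge T^{-nd\mu}$.

On the other hand, $\Theta=\det(\varphi(v_i)^\alpha)+O(T^{-\lambda})$. Expand each $\varphi^\alpha$ in powers of $v-v_1$, and expand the determinant by multilinearity in the columns. There are boundedly many terms, and only those involving $\mu$ distinct monomials survive. Hence
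$$\det(\varphi(v_i)^\alpha)=O(\rho^\beta)=O(T^{-\lambda}).$$
The implied constants depend only on $n,d,C$. So $\Theta=0$ once $T$ exceeds a constant, and then all points belonging to one cube lie on a single hypersurface of degree $\le d$. For smaller $T$ there are only boundedly many points. □

**Theorem 11.** *Given $n\ge2$ and $\varepsilon>0$, there are $d$ and $\lambda$ such that every controlled collection of nowhere dense subsets of $I^n$ has a constant $C$ with the following property. For each member $X$ and each $T\ge1$, the rational points of $I^n$ of height $\le T$ within $T^{-\lambda}$ of $X$ lie on at most $CT^\varepsilon$ hypersurfaces of degree $\le d$.*

*Proof.* Take $d,\lambda$ from Lemma 10 for $\varepsilon/2$. Apply Corollary 9 with $\eta=\varepsilon/(2\lambda)$ and $\delta=T^{-\lambda}/2$, and then apply Lemma 10 to each of the $O(T^{\varepsilon/2})$ charts. □

**Theorem 12.** *For every controlled collection $\mathcal X$ of subsets of $I^n$ and every $\varepsilon>0$ there is $C$ such that $N(X,T)\le CT^\varepsilon$ for all $X\in\mathcal X$ and $T\ge1$.*

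*Proof.* The interior of $X$ lies in $X^{\rm alg}$. The boundaries $\partial X=X\cap\operatorname{cl}([-1,2]^n\setminus X)$ are nowhere dense and form a controlled collection.

We use induction on $n$. Distinct rationals of height $\le T$ are at least $T^{-2}$ apart, so the case $n=1$ follows from Theorem 5.

Let $n\ge2$. By Theorem 11, the points to be counted lie on $O(T^{\varepsilon/2})$ hypersurfaces of degree $\le d$. It suffices to show that each of them, say $P=0$, contains $O(T^{\varepsilon/2})$ of these points, uniformly in $P$ and $X$.

Let $P(x)=0$. By considering a derivative of least order which does not vanish at $x$, we find a partial derivative $H$ of $P$ (possibly $P$ itself) and an index $j$ with $H(x)=0$ and $\partial_jH(x)\ne0$. For such $H$ and $j$, for $\sigma\in\{-1,0,1\}^d$ with $\sigma_1\ne0$, and for $\tau>0$, let $S$ be the set of $z\in I^n$ satisfying
$$H(z)=0,\qquad \partial_j^iH(z)=0\ \text{ if }\sigma_i=0,\qquad \sigma_i\,\partial_j^iH(z)\ge\tau\ \text{ if }\sigma_i\ne0\qquad(1\le i\le d).$$
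The number of triples $(H,j,\sigma)$ is bounded in terms of $n$ and $d$. If $\tau$ is small enough, the corresponding sets $S$ cover all rational zeros of $P$ in $I^n$ of height $\le T$.

By Thom's lemma, a root of a nonzero polynomial in one variable is determined by the signs of its derivatives there. So the projection $\pi$ which omits the $j$th coordinate is injective on $S$. As $S$ is compact, $\pi$ is a semialgebraic homeomorphism of $S$ onto its image. Therefore $\pi$ maps the rational points of height $\le T$ in $(X\cap S)\setminus X^{\rm alg}$ injectively to points counted by $N(\pi(X\cap S),T)$.

For fixed $j$ and $\sigma$, the sets $\pi(X\cap S)$ form a controlled collection, with $\tau$ and the coefficients of $H$ as parameters. The induction hypothesis gives the required bound. □

We now drop the standing assumption on $\mathcal R$.

**Theorem 13.** *For an expansion $\mathcal R$ of the real field the following are equivalent:*

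(1) *$\mathbf Z$ is not definable;*

(2) *for every $D_\Sigma$ set $X\subseteq\mathbf R^p\times\mathbf R^n$ and every $\varepsilon>0$ there is $C$ such that $N(X_t,T)\le CT^\varepsilon$ for all $t\in\mathbf R^p$ and $T\ge1$;*

(3) *every compact definable subset of $\mathbf R$ has few rational points.*

*Proof.* Clearly (2) implies (3), and (3) implies (1) by Example 5.

Assume (1), and let $X$ be the projection of a closed definable set $\tilde X$ of triples $(t,x,u)$. For each coordinate choose one of the four relations $z_i=\pm x_i$, $z_ix_i=\pm1$. For each of the $4^n$ choices, let $K_{t,R}$ be the set of $z\in I^n$ which are so related to some $x$ with
$$(t,x,u)\in\tilde X\quad\text{and}\quad |x|,|u|\le R\quad\text{for some }u.$$
These sets are the fibres of a closed definable set, so they form a controlled collection.

The map $z\mapsto x$ is a semialgebraic homeomorphism of $K_{t,R}$ onto a subset of $X_t$, and it preserves rationality and height. Given $t$ and $T$, take $R$ so large that the $4^n$ images cover the finitely many rational points of $X_t$ of height $\le T$. Then $N(X_t,T)$ is at most the sum of the $4^n$ numbers $N(K_{t,R},T)$. Now apply Theorem 12. □

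**Corollary 14.** *In a d-minimal expansion of the real field, every definable set has few rational points, uniformly in definable families. In an NTP$_2$ expansion of the real field, the same holds for Boolean combinations of definable open sets and their projections.*

*Proof.* These structures do not define $\mathbf Z$. In a d-minimal structure every definable set is a Boolean combination of definable open sets [18, 6], and so is $D_\Sigma$. □

**Remarks.** (1) Theorem 13 is also a test for wildness. If a closed set $X\subseteq\mathbf R^n$ satisfies $N(X,T)\ge T^\varepsilon$ for some $\varepsilon>0$ and arbitrarily large $T$, then $(\mathbf R,+,\cdot,X)$ defines $\mathbf Z$, and hence every Borel set.

(2) In an o-minimal structure every definable set is $D_\Sigma$. So the argument includes a proof of the original theorem of [20] which does not use the Yomdin–Gromov lemma.

(3) Our constants are not effective, because Lemma 4 is proved by contradiction. We have not treated algebraic points of higher degree.

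## References

[1] P. Andújar Guerrero, *NTP$_2$ topological structures*, arXiv:2604.24522.

[2] O. Belegradek, Y. Peterzil, F. Wagner, *Quasi-o-minimal groups*, arXiv:math/9705228.

[3] N. Bhardwaj, L. van den Dries, *On the Pila–Wilkie theorem*, Expo. Math. **40** (2022), 495–542.

[4] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. **59** (1989), 337–357.

[5] G. Comte, C. Miller, *Points of bounded height on oscillatory sets*, Q. J. Math. **68** (2017), 1261–1287.

[6] R. Dougherty, C. Miller, *Definable Boolean combinations of open sets are Boolean combinations of open definable sets*, Illinois J. Math. **45** (2001), 1347–1350.

[7] L. van den Dries, *The field of reals with a predicate for the powers of two*, Manuscripta Math. **54** (1985), 187–195.

[8] L. van den Dries, *Dense pairs of o-minimal structures*, Fund. Math. **157** (1998), 61–78.

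[9] P. Eleftheriou, *Counting algebraic points in expansions of o-minimal structures by a dense set*, Q. J. Math. **72** (2021), 817–833.

[10] M. Farris, P. Hieronymi, *Uniform bounds in d-minimal structures*, arXiv:2606.02316.

[11] A. Fornasiero, P. Hieronymi, C. Miller, *A dichotomy for expansions of the real field*, Proc. Amer. Math. Soc. **141** (2013), 697–698.

[12] A. Fornasiero, P. Hieronymi, E. Walsberg, *How to avoid a compact set*, Adv. Math. **317** (2017), 758–785.

[13] M. K. Fort, *Points of continuity of semi-continuous functions*, Publ. Math. Debrecen **2** (1951), 100–102.

[14] H. Friedman, K. Kurdyka, C. Miller, P. Speissegger, *Expansions of the real field by open sets: definability versus interpretability*, J. Symbolic Logic **75** (2010), 1311–1325.

[15] P. Habegger, *Diophantine approximations on definable sets*, Selecta Math. **24** (2018), 1633–1675.

[16] P. Hieronymi, C. Miller, *Metric dimensions and tameness in expansions of the real field*, Trans. Amer. Math. Soc. **373** (2020), 849–874.

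[17] P. Hieronymi, E. Walsberg, *A tetrachotomy for expansions of the real ordered additive group*, Selecta Math. **27** (2021), article 54.

[18] C. Miller, *Tameness in expansions of the real field*, in: Logic Colloquium '01, Lecture Notes in Logic **20** (2005), 281–316.

[19] C. Miller, P. Speissegger, *Expansions of the real line by open sets: o-minimality and open cores*, Fund. Math. **162** (1999), 193–208.

[20] J. Pila, A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. **133** (2006), 591–616.

[21] P. Simon, *On dp-minimal ordered structures*, J. Symbolic Logic **76** (2011), 448–460.

[22] Y. Yomdin, *Analytic reparametrization of semi-algebraic sets*, J. Complexity **24** (2008), 54–76.
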